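\documentclass[10pt]{article}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm,mathrsfs}
\usepackage[margin=1.1in]{geometry}

\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\FP}{{\rm FP}}
\newcommand{\eps}{\varepsilon}
\newcommand{\ddb}{i\partial\bar\partial}
\newcommand{\wt}{\widetilde}
\newcommand{\wh}{\widehat}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\supp}{supp}

\newtheorem{main}{Theorem}
\newtheorem{prop}[main]{Proposition}
\newtheorem{lem}[main]{Lemma}
\newtheorem{imain}{Theorem}
\renewcommand{\theimain}{\Alph{imain}}
\theoremstyle{definition}
\newtheorem{rem}[main]{Remark}

\title{Irrational pencils with arbitrary critical set}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that an irrational pencil on a compact aspherical K\"ahler manifold of dimension $n$ is a submersion if and only if the kernel of the induced morphism on fundamental groups is of type $\FP_n(\Q)$. Nicol\'as and Py had obtained this for pencils with isolated critical points. The proof detects critical points by means of unitary representations of the fundamental group. It also shows that Kotschick's conjecture on $1$-forms and the homotopy version of the smoothness conjecture of Fern\'andez de Bobadilla and Koll\'ar, both false in general, hold in the aspherical K\"ahler case.
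\end{abstract}

\section{Introduction}

\subsection{Finiteness properties and singular fibers}

A group is of type $\mathscr F_\ell$ when it has a classifying space with finitely many cells of dimension at most $\ell$. It is of type $\FP_\ell(\Q)$ when the trivial module $\Q$ has a projective resolution over the rational group ring which is finitely generated in degrees at most $\ell$. One has $\mathscr F_\ell\Rightarrow\FP_\ell\Rightarrow\FP_\ell(\Q)$. Since the works of Kapovich~\cite{kap} and of Dimca, Papadima and Suciu~\cite{dps}, singular holomorphic maps onto curves have been a source of groups without these properties; see~\cite{lp2} for an overview.

\medskip
{\bf Notations.} We write $X$ for a connected compact complex manifold of dimension $n\ge2$. An {\it irrational pencil} is a holomorphic surjection $f:X\to S$, with connected fibers, onto a closed Riemann surface of positive genus. We put $\Lambda=\ker(f_*:\pi_1(X)\to\pi_1(S))$ and let $\wh X\to X$ be the covering with fundamental group $\Lambda$.

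\medskip
Two results relate the critical points of $f$ to the finiteness properties of $\Lambda$.

\begin{main}[Kapovich~\cite{kap}]\label{thkap}
If $X$ is an aspherical surface and $f$ has critical points but no multiple fiber, then $\Lambda$ is not finitely presented.
\end{main}

\begin{main}[Nicol\'as--Py~\cite{np}]\label{thnp}
If the critical set of $f$ is finite and nonempty, then $H_n(\wh X,\Q)$ has infinite dimension. If moreover $X$ is aspherical, $\Lambda$ is not of type $\FP_n(\Q)$.
\end{main}

Theorem~\ref{thnp} rests on the fact that an isolated critical point produces vanishing cycles. A critical set of positive dimension may produce none at all. Following work of Corr\^ea and Koll\'ar~\cite{ck}, it was shown in~\cite{sw,cksw1} that there are singular pencils on projective manifolds for which $\wh X$ has the homotopy type of a finite complex. We will see that this cannot occur on an aspherical K\"ahler manifold.

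\subsection{Pencils with arbitrary critical set}

Call a connected component $Z$ of the critical set of $f$ {\it admissible} if some closed real $2$-form on $X$ has zero integral on every element of $\pi_2(X)$ and is a K\"ahler form near $Z$. An isolated critical point is always admissible: take $\ddb(\chi|z|^2)$, where $\chi$ is a cut-off function in a chart. If $X$ is aspherical and K\"ahler, every component is admissible.

\begin{imain}\label{thA}
Assume that the critical set of $f$ has an admissible component. Then $\wh X$ is not homotopy equivalent to a CW-complex with finite $n$-skeleton. If moreover $X$ is aspherical, $\Lambda$ is not of type $\FP_n(\Q)$.
\end{imain}

\begin{imain}\label{thB}
For an irrational pencil $f$ on a compact aspherical K\"ahler manifold of dimension $n$, the following are equivalent:
\begin{enumerate}
\item $f$ is a submersion;
\item $\Lambda$ has a finite classifying space;
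\item $\Lambda$ is of type $\FP_n(\Q)$.
\end{enumerate}
\end{imain}

The fiber of a submersion $X\to S$ is a closed aspherical manifold with fundamental group $\Lambda$, so Theorem~\ref{thB} is a consequence of Theorem~\ref{thA}. Here is how these statements compare with earlier work.

\smallskip
\noindent $\bullet$ Theorem~\ref{thA} contains the second assertion of Theorem~\ref{thnp}, and Theorem~\ref{thB} extends the K\"ahler case of Theorem~\ref{thkap} to all dimensions. The degree $n$ is optimal, because $\Lambda$ is of type $\mathscr F_{n-1}$ when $X$ is aspherical and the critical points are isolated~\cite{dps,np}.

\noindent $\bullet$ The assertion on Betti numbers in Theorem~\ref{thnp} does not extend. Section~\ref{example} describes a singular pencil on an aspherical projective threefold for which all the groups $H_k(\Lambda,\Z)$ are finitely generated.

\noindent $\bullet$ When $X$ is aspherical and $S$ has genus one, the failure of $\FP_n(\Q)$ was also known if the $n$-th $\ell^2$-Betti number of $X$ is nonzero, see~\cite[\S3.1]{lp2}. We assume nothing of this kind.

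\noindent $\bullet$ The examples of~\cite{sw,cksw1} show that admissibility cannot be omitted from the first assertion of Theorem~\ref{thA}. We do not know whether it can be omitted from the second one, that is, whether Theorem~\ref{thB} holds for non-K\"ahler manifolds.

\noindent $\bullet$ The topological part of our proof (Proposition~\ref{topo}) follows~\cite{kap,dps,np}. Related statements, which deduce from a finiteness property of $\wh X$ that $f$ is a homology or homotopy fiber bundle, are in~\cite{lmw,cksw2}. The new step is to go from such a conclusion to the absence of critical points.

\noindent $\bullet$ That step combines several known ideas. We use Witten's deformation~\cite{wit}, with Agmon estimates as in~\cite{hsj}, and Simpson's K\"ahler identities~\cite{sim}. The comparison of $d+df\wedge$ with $\bar\partial+df\wedge$ is the theme of the Barannikov--Kontsevich theorem, see~\cite{sab}. Twisting by a line bundle of small curvature on the universal cover comes from Gromov~\cite{gro}, and the passage from almost flat Hilbert bundles to a flat one from Hanke and Schick~\cite{hs}. Lemma~\ref{weight} is a variant of the unboundedness of Seshadri constants on large coverings, compare~\cite{tak,dd}.

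\subsection{Homotopy fiber bundles and holomorphic $1$-forms}

A proper holomorphic map $f:M\to B$ is a {\it homotopy fiber bundle} if $B$ is covered by open sets $B'$ such that $f^{-1}(b)\hookrightarrow f^{-1}(B')$ is a homotopy equivalence for all $b\in B'$. Fern\'andez de Bobadilla and Koll\'ar~\cite{fk} conjectured that a projective homotopy fiber bundle over a disk, with smooth total space, is a submersion. The counterexamples in~\cite{sw,cksw1} have simply connected fibers.

\begin{imain}\label{thC}
Let $f:M\to B$ be a proper holomorphic surjection from a K\"ahler manifold to a complex manifold. Assume that the K\"ahler class vanishes on $\pi_2$ of the fibers, for instance that the fibers are aspherical. If $f$ is a homotopy fiber bundle, then it is a submersion.
\end{imain}

Kotschick~\cite{kot} asked whether a compact K\"ahler manifold which carries a closed real $1$-form without zeros also carries a holomorphic one. The answer is positive up to dimension $3$ and negative in general, see~\cite{sw,cksw1} and the references there. For a group $G$ and a nonzero morphism $\xi:G\to\R$, let $\wh{\Q G}^{\xi}$ be the Novikov ring. It consists of the series $\sum a_\gamma\gamma$ having finitely many nonzero terms in each set $\{\xi\le c\}$.

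\begin{imain}\label{thD}
Let $X$ be a compact K\"ahler manifold of dimension $n$ whose K\"ahler class vanishes on $\pi_2(X)$, and let $G=\pi_1(X)$. Let $\alpha\ne0$ be a holomorphic $1$-form and $\xi=[\alpha+\bar\alpha]\in H^1(X,\R)$. The following are equivalent:
\begin{enumerate}
\item $\alpha$ has no zero;
\item $\xi$ is represented by a closed $1$-form without zeros;
\item $H_k(X,\wh{\Q G}^{\xi})=0$ for all $k\le n$.
\end{enumerate}
\end{imain}

When $X$ is aspherical, the third condition says that $[\xi]$ belongs to the Bieri--Neumann--Strebel--Renz invariant $\Sigma^n(G;\Q)$; this is Sikorav's theorem, see~\cite{fis}. Llosa Isenrich and Py~\cite{lp1} asked for a description of the higher invariants of such groups, and Theorem~\ref{thD} provides one in degrees at least $n$.

\section{Harmonic forms near the zeros of a $1$-form}\label{harmonic}

In this section and the next one, $M$ is a connected complex manifold of dimension $n$, possibly noncompact, $G=\pi_1(M)$, and $p:\wt M\to M$ is the universal cover. We are given:
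\begin{itemize}
\item a closed real $2$-form $\omega$ on $M$ and a real $1$-form $\theta$ on $\wt M$ with $p^*\omega=d\theta$;
\item a relatively compact open set $W\subset M$ such that $\omega$ is K\"ahler near $\overline W$;
\item a closed holomorphic $1$-form $\alpha$ near $\overline W$, whose zero set $Z$ in $\overline W$ is nonempty and contained in $W$.
\end{itemize}
By the Hurewicz theorem, $\theta$ exists as soon as $\omega$ vanishes on $\pi_2(M)$. If $M$ is compact, $W=M$ is allowed. We put $\wt W=p^{-1}(W)$, $\wt Z=p^{-1}(Z)$ and $a=\alpha+\bar\alpha$, and we keep the same names for objects lifted to $\wt W$. Cut-off functions are smooth with values in $[0,1]$.

A unitary representation $V$ of $G$, possibly of infinite dimension, defines a flat Hilbert bundle. On $V$-valued forms over $W$ we consider
$$d_t=d+t\,a\wedge,\qquad \Delta_t=d_td_t^*+d_t^*d_t .$$

\begin{prop}\label{core}
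For each $t\ge1$ there are a unitary representation $V_t$ of $G$ and a smooth $V_t$-valued $n$-form $u_t$ on $W$ such that $\Delta_tu_t=0$ and $\int_W|u_t|^2\le1$, and such that for every neighborhood $O\subset W$ of $Z$,
$$\int_O|u_t|^2\longrightarrow1\qquad(t\to\infty).$$
\end{prop}

We first construct such forms with values in a line bundle of small positive curvature on $\wt W$. We then let the curvature tend to zero.

\subsection{The Koszul--Dolbeault complex}

Consider a holomorphic Hermitian bundle with Chern connection $\nabla'+\nabla''$ and curvature $\Theta$. On forms with values in it, graded by total degree, put
$$D_t=\nabla''+t\,\alpha\wedge,\qquad D'_t=\nabla'+t\,\bar\alpha\wedge .$$
Both operators have square zero and their anticommutator is $\Theta$. Let $\Lambda_\omega$ be the adjoint of $\omega\wedge$. The usual K\"ahler identities and the pointwise identity $(\alpha\wedge)^*=-i[\Lambda_\omega,\bar\alpha\wedge]$ give, as in~\cite{sim},
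$$D_t^*=-i[\Lambda_\omega,D'_t],\qquad (D'_t)^*=i[\Lambda_\omega,D_t].$$
Hence the Laplacians $\square,\square'$ of $D_t,D'_t$ satisfy $\square=\square'+[i\Theta,\Lambda_\omega]$, and the Laplacian of $D_t+D'_t$ is $\square+\square'$. This holds for any K\"ahler metric, and has two consequences.
\begin{itemize}
\item[(K1)] For a line bundle such that $i\Theta$ is the K\"ahler form, $\|w\|^2\le\|D_tw\|^2+\|D_t^*w\|^2$ for all smooth compactly supported forms $w$ of degree $n+1$.
\item[(K2)] For a flat unitary bundle, $\Delta_t=2(D_tD_t^*+D_t^*D_t)$.
\end{itemize}

Away from $Z$ the complex is contractible. Indeed, let $\iota$ be the contraction with a smooth $(1,0)$-vector field on which $\alpha$ equals $1$. Then $D_t\iota+\iota D_t=t+\mathcal N$, where $\mathcal N$ is an operator of order zero and bidegree $(-1,1)$ which does not depend on $t$ or on the bundle. It is nilpotent, and $t+\mathcal N$ commutes with $D_t$. So $h_t=\iota(t+\mathcal N)^{-1}$ has order zero and, for $t\ge1$,
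\begin{equation}\label{homotopy}
D_th_t+h_tD_t=1,\qquad |h_t|\le C/t\ \text{ on each compact subset of }\overline W\setminus Z .
\end{equation}
If $\chi\in C_c^\infty(W)$ is a cut-off function equal to $1$ near $Z$, it follows that
\begin{equation}\label{projector}
P_t=\chi+\bar\partial\chi\wedge h_t\quad\text{commutes with }D_t,\qquad |P_t-\chi|\le C_\chi/t .
\end{equation}
The operator $P_t$ is the identity near $Z$, and $C_\chi$ does not depend on the bundle.

For $\eps>0$, let $L_\eps$ be the trivial Hermitian line bundle on $\wt W$ with the connection $d-i\eps\theta$. It is holomorphic, and $i\Theta=\eps\omega$. We fix a point $x\in\wt Z$ lying over a smooth point of the reduced space $Z$, and coordinates $z$ centered at $x$. We write $B_r=\{|z|<r\}$, and we trivialize $L_\eps$ holomorphically near $x$.

\begin{lem}\label{residue}
There is a linear form $\ell_t$ on the germs at $x$ of $D_t$-closed, square integrable, $L_\eps$-valued $n$-forms with the following properties. It vanishes on $D_ty$ when $y$ is square integrable. It takes the value $s(x)$ on $s\,dz_1\wedge\dots\wedge dz_n$ when $s$ is holomorphic. Finally, $|\ell_t(v)|\le Cr^{-n}\|v\|_{L^2(B_r)}$ for small $r$, with $C$ independent of $r$ and $v$.
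\end{lem}

\begin{proof}
Let $v$ be an $L^2$ form of degree $k\le n$ on $B_r$ such that $D_tv$ has type $(k+1,0)$. We claim that $v=D_ty+\sigma$, where $y\in L^2$ and $\sigma$ is a holomorphic $k$-form with $\|\sigma\|\le C\|v\|$. Let $j$ be minimal with $v^{j,k-j}\neq0$. This component is $\bar\partial$-closed. If $j<k$, H\"ormander's theorem on the ball writes it as $\bar\partial y$ with $\|y\|\le C\|v\|$, uniformly in $r$. Replacing $v$ by $v-D_ty$ increases $j$, and the claim follows by induction.

For $v$ closed of degree $n$, let $\ell_t(v)$ be the coefficient of $\sigma$ at $x$. This is well defined. Indeed, if a holomorphic $n$-form $\sigma$ equals $D_ty$, the claim applied to $y$ gives $\sigma=t\alpha\wedge\sigma'$ with $\sigma'$ holomorphic, and $\alpha(x)=0$. The estimate follows from the mean value inequality.
\end{proof}

\subsection{A weight with a logarithmic pole}

\begin{lem}\label{weight}
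For each $\eps>0$ there are an open neighborhood $W'\Subset W$ of $Z$ and a smooth function $\varphi$ on $\wt W\setminus\{x\}$ such that $\varphi$ vanishes outside a compact subset of $\wt W$, $\varphi=(n+1)\log|z|^2$ near $x$, and
$$\eps\omega+\ddb\varphi>0\quad\text{on }p^{-1}(\overline{W'})\setminus\{x\}.$$
\end{lem}

\begin{proof}
By compactness, it is enough to obtain the inequality at the points of $\wt Z\setminus\{x\}$. Let $Y^\circ$ be the connected component of the smooth locus of $Z$ containing $p(x)$, and let $Y$ be its closure. If $Y$ is a point, we multiply $(n+1)\log|z|^2$ by a cut-off function. Assume now that $\dim Y>0$.

{\it Step 1: sections.} By Hironaka's theorem there is a resolution $\nu:Y'\to Y$, which is an isomorphism over $Y^\circ$, and an effective divisor $E$ with support $\nu^{-1}(Y\setminus Y^\circ)$ such that $\mathcal O(-E)$ is $\nu$-ample. For a suitable metric on $\mathcal O(-E)$ and large $k$, the form $k\nu^*\omega+i\Theta(\mathcal O(-E))$ is K\"ahler. Let $\wt Y'$ be the component of $Y'\times_M\wt M$ containing $x$, and let $\wt Y^\circ\subset\wt Y'$ be the part over $Y^\circ$, which is also an open subset of $\wt Z$. The curvature of $A=\nu^*L_k\otimes\mathcal O(-E)$ on $\wt Y'$ is the lift of a K\"ahler form on the compact manifold $Y'$. Let $\mathcal B$ be the space of $L^2$ holomorphic sections of $A$. By the mean value inequality, its elements tend to zero at infinity.

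Fix a metric on $Y'$. After multiplying $k$ and $E$ by a large integer, we may assume that elements of $\mathcal B$ can take arbitrary values on any finite set of points at mutual distances at least $1$. This is the standard application of the H\"ormander--Demailly estimates on a complete K\"ahler manifold~\cite[Ch.~VIII]{dem}. One uses a sum of weights with logarithmic poles at these points and with disjoint supports. Their complex Hessians have a uniform lower bound because $Y'$ is compact.

Choose an integer $m$ with $\eps m/2k>n+1$. The sections vanishing to order at least $m$ at $x$ form a subspace of finite codimension in $\mathcal B$. By the interpolation property, their common zero set $T$ cannot contain infinitely many points at mutual distances at least $1$. So $T$ is compact. Its image in $\wt W$ is a compact analytic set. As the K\"ahler form of $\wt W$ is exact, this image is finite by Stokes' theorem. Thus $x$ is isolated in $T$. We can therefore find a small ball $B=B_r$ and finitely many sections $s_j\in\mathcal B$, vanishing to order at least $m$ at $x$, without common zero on $\partial B\cap\wt Y^\circ$.

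{\it Step 2: the weight on $\wt Z$.} View the $s_j$ as sections of $L_k$ on $\wt Y^\circ$ and put $\psi=\frac{\eps}{2k}\log\sum|s_j|^2$. Then $\ddb\psi\ge-\frac\eps2\omega$, and $\psi-(n+1)\log|z|^2$ tends to $-\infty$ at $x$. The sets $\{\psi\ge-c\}$ are compact in $\wt Y^\circ$, since the $s_j$ tend to zero at infinity and along $E$. Let $\wt\max$ be a regularized maximum~\cite[\S I.5]{dem} and define
$$\varphi_0=\wt\max\big(\psi+c,\,(n+1)\log|z|^2\big)\ \text{ in }B,\qquad \varphi_0=\wt\max(\psi+c,\,0)\ \text{ outside }B .$$
For large $c$, both expressions equal $\psi+c$ near $\partial B$. So $\varphi_0$ is smooth on $\wt Y^\circ\setminus\{x\}$, where it satisfies $\ddb\varphi_0\ge-\frac\eps2\omega$. It equals $(n+1)\log|z|^2$ near $x$ and vanishes outside a compact subset of $\wt Y^\circ$.

{\it Step 3: extension.} Extend $\varphi_0$ to a smooth function $\varphi_1$ on $\wt W\setminus\{x\}$, equal to $(n+1)\log|z|^2$ near $x$, whose support is compact and meets $\wt Z$ only in $\wt Y^\circ$. There is a compact set $K\subset\wt Y^\circ\setminus\{x\}$ such that $\ddb\varphi_1\ge0$ at the points of $\wt Z\setminus(K\cup\{x\})$. Cover $K$ by finitely many charts avoiding $x$, in which $\wt Z$ is the zero set of a holomorphic submersion $e_i$. Put $q=\sum\tau_i|e_i|^2$, where the $\tau_i$ are cut-off functions in these charts with positive sum on $K$. At the points of $\wt Z$ the form $\ddb q$ is semipositive, and at the points of $K$ its kernel is $T\wt Y^\circ$. On this kernel $\eps\omega+\ddb\varphi_1$ is positive. Hence $\varphi=\varphi_1+Cq$ has the required properties for large $C$.
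\end{proof}

\begin{lem}\label{nonvanishing}
For all $\eps>0$ and $t\ge1$, there is a $D_t$-closed $L^2$ form $v$ of degree $n$ on $\wt W$, with values in $L_\eps$, such that $\ell_t(v)\ne0$.
\end{lem}

\begin{proof}
Take $\varphi$ and $W'$ as in Lemma~\ref{weight}. Let $\mathcal W$ be the blow-up of $p^{-1}(W')$ at $x$, with exceptional divisor $E_x$. The form $\omega'=\eps\omega+\ddb\varphi$ extends to a K\"ahler form on $\mathcal W$. Multiplying the metric of $L_\eps$ by $e^{-\varphi}$ gives a smooth metric on $L'=L_\eps\otimes\mathcal O(-(n+1)E_x)$, with $i\Theta=\omega'$. We use these metrics for the moment.

Let $\tau\ge1$, and let $D$ be the maximal closed extension of $D_\tau$ on $L'$-valued $L^2$ forms on $\mathcal W$. For $w$ of degree $n+1$ in the domains of $D$ and of its Hilbert space adjoint $D^*$, put $Q(w)=\|Dw\|^2+\|D^*w\|^2$. Choose a cut-off function $\chi\in C_c^\infty(W')$ equal to $1$ near $Z$, and a cut-off function $\chi'$ which vanishes near $Z$ and equals $1$ on $\supp(1-\chi)$. The form $\chi w$ is a limit, in the graph norm, of smooth compactly supported forms: cut it off at infinity with functions whose gradients tend uniformly to zero, and mollify. So (K1) gives
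$$\|\chi w\|^2\le Q(\chi w)\le 2Q(w)+C\|\chi'w\|^2 .$$
Next, \eqref{homotopy} applied to $w'=\chi'w$ gives $\|w'\|^2=\langle h_\tau w',D^*w'\rangle+\langle h_\tau Dw',w'\rangle$, whence
$$\|\chi'w\|^2\le C\tau^{-2}Q(\chi'w)\le C'\tau^{-2}\big(Q(w)+\|w\|^2\big).$$
The constants do not depend on $\tau$. We fix $\tau$ large, and obtain $\|w\|^2\le C''Q(w)$. Consequently every $D$-closed form of degree $n+1$ is $D$-exact.

Let $\sigma=dz_1\wedge\dots\wedge dz_n$, seen as an $L_\eps$-valued form near $x$, and let $\chi_x$ be a cut-off function with small support, equal to $1$ near $x$. The form $D_\tau(\chi_x\sigma)=\bar\partial\chi_x\wedge\sigma$ is closed, and has compact support disjoint from $x$. It therefore equals $Dy$ for some $y$ orthogonal to $\ker D$. Then $D^*y=0$, so $y$ is smooth on $\mathcal W$ by ellipticity.

We return to the original metrics and view $y$ as an $L_\eps$-valued form on $p^{-1}(W')\setminus\{x\}$. Since $\omega'\le C|z|^{-2}\omega$ near $x$, we have $|y|=O(|z|^{n+1}|z|^{-n})=O(|z|)$. In particular $y$ is square integrable and the equation $D_\tau y=\bar\partial\chi_x\wedge\sigma$ holds across $x$. Letting $r\to0$ in Lemma~\ref{residue} gives $\ell_\tau(y)=0$. Thus $\chi_x\sigma-y$ is a $D_\tau$-closed $L^2$ form on $p^{-1}(W')$, on which $\ell_\tau$ equals $1$.

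Multiplying its component of type $(j,n-j)$ by $(t/\tau)^j$, we get a $D_t$-closed form on which $\ell_t$ equals $(t/\tau)^n$. Finally we apply the operator $P_t$ associated with $\chi$ and extend by zero to $\wt W$.
\end{proof}

\subsection{Proof of Proposition~\ref{core}}

Fix $t\ge1$. For each $\eps\in(0,1]$, the linear form $\ell_t$ is continuous and nonzero on the Hilbert space of $D_t$-closed, $L_\eps$-valued, $L^2$ forms of degree $n$ on $\wt W$. Write it as $\langle\,\cdot\,,u\rangle$ with $u$ in this space. It vanishes on exact forms, so
\begin{equation}\label{harm}
D_tu=0,\qquad D_t^*u=0
\end{equation}
in the sense of distributions, and $u$ is smooth. For any $\chi$ as in~\eqref{projector} we have $\langle P_tu,u\rangle=\ell_t(P_tu)=\ell_t(u)=\|u\|^2$. After rescaling $u$ to have norm $1$, this gives
\begin{equation}\label{mass}
\int_{\wt W}\chi|u|^2\ge1-C_\chi/t .
\end{equation}
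The point is that $C_\chi$ does not depend on $\eps$.

As $\wt M$ is simply connected, $\gamma^*\theta-\theta=dc_\gamma$ for $\gamma\in G$, with $c_\gamma$ a real function. The forms $u_\gamma=e^{-i\eps c_\gamma}\gamma^*u$ again satisfy~\eqref{harm}. Together they define an $\ell^2(G)$-valued form $\mathbf u_\eps=(u_\gamma)_{\gamma\in G}$ on $\wt W$. The functions $\gamma'^*c_\gamma+c_{\gamma'}-c_{\gamma\gamma'}$ are constant. Hence there are unitary operators $\pi_\eps(\gamma)$ of $\ell^2(G)$ such that
$$\gamma^*\mathbf u_\eps=e^{i\eps c_\gamma}\,\pi_\eps(\gamma)\,\mathbf u_\eps .$$
The function $|\mathbf u_\eps|^2$ descends to $W$, where its integral is $1$. The coefficients of the elliptic system~\eqref{harm} are smooth in $\eps\in[0,1]$. Applying the interior estimates to each $u_\gamma$ and summing over $\gamma$, we bound all derivatives of $\mathbf u_\eps$ on compact sets, uniformly in $\eps$.

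Let $\eps=1/j$ and fix a nonprincipal ultrafilter on the integers $j$. The $\mathbf u_\eps$ define a form $\mathbf u$ with values in the Hilbert space ultrapower of $\ell^2(G)$, and the $\pi_\eps(\gamma)$ define unitary operators $\pi(\gamma)$ of this space. By the uniform bounds and Taylor's formula, $\mathbf u$ is smooth, its derivatives are the ultralimits of those of $\mathbf u_\eps$, and $|\mathbf u_\eps|^2\to|\mathbf u|^2$ locally uniformly along the ultrafilter. So $\mathbf u$ solves~\eqref{harm} with $\eps=0$, and $\gamma^*\mathbf u=\pi(\gamma)\mathbf u$. This last relation shows that $\pi$ is a unitary representation on the closed span $V_t$ of the values of $\mathbf u$, and that $\mathbf u$ descends to a $V_t$-valued form $u_t$ on $W$.

We have $\Delta_tu_t=0$ by (K2), $\int_W|u_t|^2\le1$, and $\int_W\chi|u_t|^2\ge1-C_\chi/t$ by~\eqref{mass}. Taking $\chi$ supported in $O$ completes the proof.\hfill$\Box$

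\section{Vanishing cycles with unitary coefficients}\label{cycles}

We keep the setting of Section~\ref{harmonic}. We assume in addition that $\alpha=\frac12dg$, where $g$ is a holomorphic function on an open set $N\supset\overline W$ which vanishes on $Z$. Thus $a=d\re g$. For $r>0$ we define the following subsets of $N$:
$$U=\{|g|<r\},\qquad U_\pm=\{r/2<|g|<r,\ \pm\re g>-r/4\}.$$

\begin{prop}\label{local}
There is a unitary representation $V$ of $G$ such that $H^*(U,U_-;V)\neq0$ for all small enough $r$.
\end{prop}

We let $t$ run through the positive integers and take for $V$ the Hilbert sum of the $V_t$. We begin with an Agmon estimate for the forms $u_t$.

\begin{lem}\label{agmon}
Let $\rho\ge0$ be a Lipschitz function with compact support in $W$, vanishing on $Z$, with $|d\rho|\le|a|$ almost everywhere. Then $\|e^{t\rho}u_t\|\le e^{o(t)}$.
\end{lem}

\begin{proof}
The operator $\Delta_t$ is the sum of $\Delta_0+t^2|a|^2$ and of $t$ times a bounded operator of order zero. As $\Delta_tu_t=0$, integration by parts gives, for $\zeta$ Lipschitz with compact support in $W$,
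\begin{equation}\label{ims}
\int(t^2|a|^2-Ct)\,\zeta^2|u_t|^2\le\|d_t(\zeta u_t)\|^2+\|d_t^*(\zeta u_t)\|^2=\int|d\zeta|^2|u_t|^2 .
\end{equation}
Let $0<\eta<1$ and take $\zeta=\chi_1e^{(1-\eta)t\rho}$, where $\chi_1\in C_c^\infty(W)$ is a cut-off function equal to $1$ near $\supp\rho$. We get $\int(\eta t^2|a|^2-Ct)\zeta^2|u_t|^2\le C'$. On the compact set $\{\rho\ge\eta\}$, which misses $Z$, the factor in parentheses is at least $1$ for large $t$. Elsewhere it is at least $-Ct$, and $\zeta\le e^{\eta t}$. So $\|\zeta u_t\|^2\le C'+(Ct+1)e^{2\eta t}$ for large $t$. Since $\rho$ is bounded and $\eta$ is arbitrary, the lemma follows.
\end{proof}

\noindent{\it Proof of Proposition~\ref{local}.} Fix a cut-off function $\chi\in C_c^\infty(W)$ equal to $1$ near $Z$ and put $w_t=\chi u_t$, extended by zero. Apply Lemma~\ref{agmon} to a small multiple of a cut-off function which is compactly supported in $W\setminus Z$ and equals $1$ on $\supp d\chi$. With the equality in~\eqref{ims}, this gives $c>0$ such that
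$$\|d_tw_t\|+\|d_t^*w_t\|\le e^{-2ct+o(t)}.$$
Let $\chi_2\in C_c^\infty(W)$ be a cut-off function equal to $1$ on $\supp\chi$, and let $r\le c$ be so small that $r|d\chi_2|\le|a|$. Since $g$ is holomorphic, $\big|d|g|\big|\le|a|$. Lemma~\ref{agmon} therefore applies to $\min(|g|,r\chi_2)$ and gives $\|e^{t|g|}w_t\|_U\le e^{o(t)}$. Here and below, a subscript indicates the set on which the $L^2$ norm is taken. Consider the $n$-forms
$$A_t=e^{t\re g}\,w_t,\qquad B_t=e^{-t\re g}*w_t$$
on $U$. We have $|dA_t|=e^{t\re g}|d_tw_t|$ and $|dB_t|=e^{-t\re g}|d_t^*w_t|$. Moreover $|g|\pm\re g>r/4$ on $U_\pm$. Hence
\begin{equation}\label{bounds}
\begin{gathered}
\|A_t\|_U+\|B_t\|_U\le e^{o(t)},\\
\|A_t\|_{U_-}+\|B_t\|_{U_+}+\|dA_t\|_U+\|dB_t\|_U\le e^{-rt/4+o(t)} .
\end{gathered}
\end{equation}
We will see that the pairing of $A_t$ with $B_t$ tends to $1$, while the vanishing of $H^*(U,U_-;V)$ would force it to tend to $0$.

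For an open set $O$, let $\mathcal E^k(O)$ be the Fr\'echet space of $V$-valued $k$-forms $A$ on $O$ such that $A$ and $dA$ are in $L^2_{\rm loc}$. These spaces form a fine resolution of the local system $V$: apply the $L^2$ Poincar\'e lemma to each coordinate in an orthonormal basis. So $H^*(U,U_-;V)$ is the cohomology of
$$\mathcal C^k=\mathcal E^k(U)\oplus\mathcal E^{k-1}(U_-),\qquad \delta(A,b)=(dA,\ A|_{U_-}-db).$$
Let $\kappa$ be a cut-off function of $|g|$, equal to $1$ for $|g|\le2r/3$ and to $0$ for $|g|\ge3r/4$. Let $\psi$ be a cut-off function of $\re g$, equal to $1$ for $\re g\le0$ and to $0$ for $\re g\ge r/8$. Then $\psi\,d\kappa$ is supported in $U_-$, while $(1-\psi)d\kappa$ and $d\psi\wedge d\kappa$ are supported in $U_+$. Using the Hermitian product of $V$ in the wedge product with $B_t$, define a linear form on $\mathcal C^n$ by
$$\lambda_t(A,b)=\int\kappa\,A\wedge B_t+\int\psi\,d\kappa\wedge b\wedge B_t .$$
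For $(A,b)\in\mathcal C^{n-1}$, Stokes' formula gives
\begin{align*}
\lambda_t(\delta(A,b))={}&-\int(1-\psi)\,d\kappa\wedge A\wedge B_t\pm\int d\psi\wedge d\kappa\wedge b\wedge B_t\\
&\pm\int\kappa\,A\wedge dB_t\pm\int\psi\,d\kappa\wedge b\wedge dB_t .
\end{align*}
All the integrands are supported in compact subsets of $U$ (of $U_-$, for those containing $b$) which do not depend on $t$. By~\eqref{bounds}, there are thus continuous seminorms on $\mathcal C^n$ and $\mathcal C^{n-1}$, both denoted by $q$, such that
\begin{equation}\label{lambda}
|\lambda_t(y)|\le e^{o(t)}q(y)\quad(y\in\mathcal C^n),\qquad |\lambda_t(\delta y)|\le e^{-rt/4+o(t)}q(y)\quad(y\in\mathcal C^{n-1}).
\end{equation}
Put $y_t=(A_t,0)$. By Proposition~\ref{core},
$$\lambda_t(y_t)=\int\kappa\chi^2|u_t|^2\longrightarrow1 .$$
By~\eqref{bounds}, each continuous seminorm is at most $e^{o(t)}$ on $y_t$ and at most $e^{-rt/4+o(t)}$ on $\delta y_t$.

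Suppose that $\mathcal C^*$ is exact. By the open mapping theorem, $\delta$ is then an open map onto the space of cocycles in each degree. So there is a continuous seminorm $q'\ge q$ on $\mathcal C^n$ such that each $n$-cocycle $y$ has a primitive on which $q$ is at most $q'(y)+1$. For the same reason, there are $y'_t\in\mathcal C^n$ with $\delta y_t'=\delta y_t$ and $q'(y'_t)\le e^{-rt/4+o(t)}$. Hence $y_t=y'_t+\delta y''_t$ with $q(y''_t)\le e^{o(t)}$. Now~\eqref{lambda} gives $\lambda_t(y_t)\to0$, a contradiction.\hfill$\Box$

\section{Proofs of the theorems}

\subsection{Irrational pencils}

Let $f:X\to S$ be an irrational pencil, $G=\pi_1(X)$, and let $\wt X$ be the universal cover of $X$. Consider the following condition:
\begin{itemize}
\item[(F)] the chain complex $C_*(\wt X,\Q)$ is homotopy equivalent, over $\Q\Lambda$, to a nonnegative complex of projective modules which are finitely generated in degrees at most $n$.
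\end{itemize}
It holds if $\wh X$ is homotopy equivalent to a complex with finite $n$-skeleton. It also holds if $X$ is aspherical and $\Lambda$ is of type $\FP_n(\Q)$, since $C_*(\wt X,\Q)$ is then a free resolution of $\Q$.

\begin{prop}\label{topo}
Assume {\rm(F)}. Let $U$ be the preimage of a small disk around a critical value of $f$, and let $F\subset U$ be a smooth fiber. Then $H^*(U,F;V)=0$ for every $\Q G$-module $V$.
\end{prop}

\begin{proof}
Lift $f$ to a map $\wt f:\wt X\to\wh S$, where the plane $\wh S$ is the universal cover of $S$. Let $\wt F$ be the preimage of a regular value $s_0$. The group $\Lambda$ acts freely and cocompactly on $\wt F$. For each critical value $s\in\wh S$, take a small closed disk $\mathbb D_s$ around $s$ and a point $b_s\in\partial\mathbb D_s$. Put $K_j(s)=H_j(\wt f^{-1}(\mathbb D_s),\wt f^{-1}(b_s);\Q)$.

Exhaust $\wh S$ by closed disks, each containing one more $\mathbb D_s$ than the previous one, and join the points $b_s$ to $s_0$ by arcs which meet only at $s_0$. Over the regular values, $\wt f$ is a $\Lambda$-equivariant fiber bundle. So the preimage of each large disk retracts onto the preimage of the small disks and arcs that it contains. By excision and passage to the limit, we get an isomorphism of $\Q\Lambda$-modules
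\begin{equation}\label{sum}
H_j(\wt X,\wt F;\Q)\simeq\bigoplus_sK_j(s).
\end{equation}

Suppose that this module is nonzero for some $j\le n$, and take $j$ minimal. If $K_j(s)\ne0$, the same holds for the infinitely many translates of $s$ under $\pi_1(S)$. So the module~\eqref{sum} is not finitely generated. On the other hand, by (F), $C_*(\wt X,\wt F;\Q)$ is homotopy equivalent to a nonnegative complex of projective modules, finitely generated in degrees at most $n$. This complex is exact below degree $j$, so its $j$-cycles form a direct summand of its $j$-chains. Its $j$-th homology is therefore finitely generated, a contradiction. Thus $K_j(s)=0$ for all $s$ and all $j\le n$.

It follows that the relative rational chain complex of the preimage of $(U,F)$ in $\wt X$, which is free over $\Q G$, is exact in degrees at most $n$. It then has a contracting homotopy in these degrees. Hence $H_j(U,F;V)=H^j(U,F;V)=0$ for $j\le n$ and all $V$. Finally, split the boundary of $\overline U$ into the preimages $\partial_\pm$ of two half-circles. Each of them retracts onto a smooth fiber. By Poincar\'e--Lefschetz duality, $H^k(\overline U,\partial_-;V)\simeq H_{2n-k}(\overline U,\partial_+;V)=0$ for $k\ge n$.
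\end{proof}

\noindent{\it Proof of Theorem~\ref{thA}.} Let $Z$ be an admissible component and $\omega$ the corresponding $2$-form. Let $g$ be the composition of $f$ with a coordinate centered at the point $f(Z)$. It is defined on the preimage $N$ of a disk. The setting of Section~\ref{cycles} is realized with $M=X$ and with $W$ a small neighborhood of $Z$. For small $r$, the set $U_-$ is the preimage of a contractible set of regular values, so it retracts onto a smooth fiber $F$. Proposition~\ref{local} gives $H^*(U,F;V)\ne0$ for some $V$. By Proposition~\ref{topo}, condition (F) fails. This proves both assertions.\hfill$\Box$

\subsection{Homotopy fiber bundles}

\noindent{\it Proof of Theorem~\ref{thC}.} Suppose that $f$ has a critical point. After shrinking $B$ around its image and passing to a component of $M$, we may assume that $M$ is connected and that the inclusion of each fiber in $M$ is a homotopy equivalence. The K\"ahler form is then exact on $\wt M$. By proper base change, the sheaves $R^kf_*V$ are constant for every local system $V$ on $M$.

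Let $\Sigma\subset T^*B$ be the set of pairs $(b,\eta)$ such that $\eta\circ df_x=0$ for some $x\in f^{-1}(b)$. It is a closed analytic set, as $f$ is proper, and it is not contained in the zero section. It is isotropic, because it is the image of the set $\{(x,\eta):\eta\circ df_x=0\}$, on which the pull-back of the Liouville form vanishes.

Pick a smooth point $(b,\eta)$ of $\Sigma$ with $\eta\neq0$. Choose a Lagrangian subspace at this point which meets trivially both the tangent space of $\Sigma$ and the vertical space. It is tangent to the graph of $dy_1$, for some holomorphic function $y_1$ near $b$ with $y_1(b)=0$ and $dy_1(b)=\eta$. Complete $y_1$ to coordinates on a polydisk $P$ around $b$, so small that the graph of $dy_1$ meets $\Sigma$ only at $(b,\eta)$. The critical set $Z$ of $g=y_1\circ f$ on $N=f^{-1}(P)$ is then nonempty and contained in $f^{-1}(b)$, hence compact.

Proposition~\ref{local} yields $H^*(U,U_-;V)\ne0$ for some $V$. But $U$ and $U_-$ are preimages of contractible open subsets of $P$. The Leray spectral sequence shows that $H^*(U;V)\to H^*(U_-;V)$ is an isomorphism, a contradiction.\hfill$\Box$

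\subsection{Holomorphic $1$-forms}

\noindent{\it Proof of Theorem~\ref{thD}.} The implication $(1)\Rightarrow(2)$ is clear. The Novikov homology of a class represented by a closed form without zeros vanishes, see~\cite{lat}, so $(2)\Rightarrow(3)$.

Assume (3). Let $C_*$ be the finite free $\Q G$-complex of a triangulation of $X$, lifted to $\wt X$. Over the Novikov ring it has a contracting homotopy in degrees at most $n$. Truncating the series which occur in this homotopy, we obtain $\Q G$-linear maps $H:C_k\to C_{k+1}$ for $k\le n$ such that the matrix entries of
$$\phi=1-\partial H-H\partial:C_{\le n}\to C_{\le n}$$
are supported in $\{\xi>0\}$. Let $(V,\pi)$ be a unitary representation, and let $V(t)$ denote the representation $\gamma\mapsto e^{-t\xi(\gamma)}\pi(\gamma)$. The chain map $\phi$ acts on the cochains with coefficients in $V(t)$ with a norm that tends to $0$ as $t\to\infty$, uniformly in $V$. For large $t$, the null-homotopic map $1-\phi$ is thus invertible on cochains of degree at most $n$. So $H^n(X,V(t))=0$ for all $V$.

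After replacing $\alpha$ by $-\alpha$ if necessary, $V(t)$ is the monodromy of the flat connection $d_t$. Suppose that $\alpha$ has a zero, and apply Proposition~\ref{core} with $W=M=X$. For large $t$ we obtain $u_t\ne0$ with $\Delta_tu_t=0$. As $X$ is compact, $d_tu_t=d_t^*u_t=0$. So $u_t$ is $d_t$-closed and orthogonal to the $d_t$-exact forms, and $H^n(X,V_t(t))\neq0$. This contradiction proves (1).\hfill$\Box$

\begin{rem}
Theorem~\ref{thB} has an analog for maps to tori. Let $X$ be aspherical and K\"ahler, and let $f:X\to T$ be a holomorphic map to a complex torus such that $f_*\pi_1(X)$ has finite index in $\pi_1(T)$. Then $\ker f_*$ is of type $\FP_n(\Q)$ if and only if $f$ is a submersion. Indeed, if this kernel is of type $\FP_n(\Q)$, the Bieri--Renz theorem (\cite{br}, and~\cite{fis} for rational coefficients) places every nonzero character vanishing on it in $\Sigma^n(G;\Q)$. By Theorem~\ref{thD}, the pull-back of a nonzero holomorphic $1$-form on $T$ then has no zero, so $f$ is a submersion. The converse follows from the homotopy exact sequence.
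\end{rem}

\section{An example built from cyclic covers}\label{example}

We finish by showing that the homology of $\Lambda$ with trivial coefficients need not detect the critical points. We apply the quotient construction of Corr\^ea and Koll\'ar~\cite{ck} to a pencil of the kind studied in~\cite{dps}.

Let $E$ and $E'$ be elliptic curves. Let $p_1:C_1\to E$ and $p_2:C_2\to E$ be ramified cyclic covers of degrees $2$ and $3$. They are surjective on fundamental groups, so $p_1+p_2:Y=C_1\times C_2\to E$ is an irrational pencil~\cite[\S1.1]{np}. It is invariant under $\mu_6=\mu_2\times\mu_3$. Its critical points are fixed by this group, and have the local form $z_1^2+z_2^3$. Let $\mu_6$ act freely on $E'$ by translations. Then $X=(Y\times E')/\mu_6$ is an aspherical projective threefold, and $p_1+p_2$ induces an irrational pencil $f:X\to E$. Its critical set is a nonempty union of elliptic curves.

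\begin{prop}
For this pencil, $H_k(\Lambda,\Z)$ is finitely generated for every $k$.
\end{prop}

\begin{proof}
Let $F\subset\wh X$ and $F_Y\subset\wh Y$ be smooth fibers over the same point. The pair $(\wh X,F)$ is a bundle over $E'/\mu_6$ with fiber $(\wh Y,F_Y)$, and its monodromy is a surjection $\Z^2\to\mu_6$. The argument leading to~\eqref{sum} shows that $H_*(\wh Y,F_Y;\Z)$ is a direct sum of copies of the Milnor lattice of $z_1^2+z_2^3$. A generator $\gamma$ of $\mu_6$ acts on this lattice with $\gamma^2-\gamma+1=0$, so $\gamma-1$ is invertible. The homology of $\Z^2$ with coefficients in $H_*(\wh Y,F_Y;\Z)$ therefore vanishes. By the Serre spectral sequence, $H_*(\wh X,F;\Z)=0$. Thus $H_*(\Lambda,\Z)\simeq H_*(F,\Z)$, and $F$ is compact.
\end{proof}

\end{document}
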